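\documentclass{article}
\usepackage{amsmath,amssymb,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\proof}{\noindent{\em Proof\quad}}
\newcommand{\myqed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\title{Stability of multi-solitons for the subcritical nonlinear Schr\"odinger equation and the existence of asymptotic velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study $i\partial_tu+\frac12\Delta u+f(u)=0$ on $\R^d$, $d\ge1$, with $f$ phase invariant and energy subcritical. The first theorem shows that a sum of stable solitons, far apart and receding from one another, is orbitally stable in $H^1$ for all positive time, provided the frequencies and velocities satisfy $|\omega_k-\omega_l|<\frac12|v_k-v_l|^2$. No flatness of $f$ at the origin is needed. The theorem therefore covers the powers $f(u)=|u|^{p-1}u$, $1<p<1+\frac4d$, which were left open by Martel, Merle and Tsai. The second theorem shows that, for every solution bounded in $H^1$, the distribution of $x/t$ under $|u|^2dx$ converges as $t\to\infty$. Both results come from a localized augmented Hamiltonian whose cut-off functions are chosen by a variational problem, which forces them to be constant near every concentration of mass in the solution.
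\end{abstract}

\tableofcontents

\section{Statement of results}

\subsection{Introduction}

This article concerns the behaviour for large time of solutions of the nonlinear Schr\"odinger equation which contain several solitons. The results are described informally in \S\ref{informal} and compared with earlier work in \S\ref{related}. After the background in \S\ref{cauchy} and \S\ref{hyp}, they are stated as theorems \ref{stab} and \ref{vel} in \S\ref{main}.

\subsubsection{The equation}\label{eqn}

The unknown is a complex function $u(t,x)$, $x\in\R^d$, which solves
\begin{equation}\label{nls}
i\partial_tu+\tfrac12\Delta u+f(u)=0 .
\end{equation}
Two hypotheses on $f$ are in force throughout.
\begin{itemize}
\item[(H1)] Phase invariance: $f(z)=g(|z|^2)z$ with $g$ real and continuous, and $f$ is $C^1$ as a map of $\R^2$.
\item[(H2)] Sub-criticality: $|Df(z)|\le C(|z|^{p_1-1}+|z|^{p_2-1})$, where $1<p_1\le p_2$ and $(d-2)p_2<d+2$.
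\end{itemize}
Put $G(s)=\int_0^sg$ and $N(s)=sg(s)-G(s)$. The mass density, momentum density and energy are
\[
\rho=|u|^2,\qquad j=\operatorname{Im}(\bar u\nabla u),\qquad E(u)=\int\tfrac12|\nabla u|^2-G(\rho).
\]

\subsubsection{Solitons}\label{sol}

Let $Q_k$, $1\le k\le K$, be positive solutions of $-\frac12\Delta Q_k+\omega_kQ_k=f(Q_k)$, with $\omega_k>0$. Given velocities $v_k\in\R^d$, define
\[
R_k(x_k,\theta_k)(x)=e^{i\theta_k+iv_k\cdot(x-x_k)}Q_k(x-x_k).
\]
This solves \eqref{nls} when $\dot x_k=v_k$ and $\dot\theta_k=\omega_k+\frac12|v_k|^2$. For $f(u)=|u|^{p-1}u$ with $p<1+\frac4d$, a single soliton is orbitally stable \cite{CL,W86}. In the same range Martel and Merle \cite{MM} constructed {\em multi-solitons}, that is, solutions which converge in $H^1$ as $t\to\infty$ to a sum of solitons with any distinct velocities.

\subsubsection{Informal statement of results}\label{informal}

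\begin{quote}\em
Stable solitons which are far apart and receding keep their shapes and velocities for all time, up to an error comparable to the initial $H^1$ perturbation, provided $|\omega_k-\omega_l|<\frac12|v_k-v_l|^2$ for $k\ne l$. Moreover, in any solution bounded in $H^1$, every persistent lump of mass has a limiting mean velocity.
\end{quote}

\subsubsection{Motivation and related work}\label{related}

Martel, Merle and Tsai proved stability in the energy space for sums of solitons of the subcritical generalized KdV equations \cite{MMT1}. In \cite{MMT2}, the closest earlier work, they treated \eqref{nls} for $d\le3$. They needed two assumptions: the relative speeds are large enough, and $f$ is sufficiently flat at the origin. The second excludes every pure power whose solitons are stable. Stability for these powers is a well known open problem; see \cite{Martel,LW} for discussions.

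For the cubic equation on the line the problem has been solved using integrability; see Koch and Tataru \cite{KT} and the references there. The asymptotic stability theorems of Perelman \cite{Per} and of Rodnianski, Schlag and Soffer \cite{RSS} require flat nonlinearities, spectral assumptions and localized perturbations. We know of no previous proof of stability under general $H^1$ perturbations for any non-integrable subcritical power.

The obstacle can be described as follows. The method of \cite{MMT2} separates the solitons by moving walls, and proves that a combination of the masses and momenta in the resulting cells is almost monotone. A wall of width $h(t)\le Ct$ produces an error $h^{-1}\int_{\rm wall}|u|^{p+1}$. When $p<1+\frac4d$ there are solitons of arbitrarily small $H^1$ norm. If one of these travels along a wall, the error is not integrable in time, and it cannot be absorbed pointwise in time by the kinetic term.

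Our remedy is suggested by the work of Long and Stuart \cite{LS} on a charged soliton in an external electromagnetic field. They control the perturbation by an augmented Hamiltonian, and they choose the gauge {\em in terms of the solution}, so that the external potential vanishes on the world line of the soliton. In our problem the free choice is the position of the walls, and the walls play the part of the external field. We place them so that they miss the world lines of all the lumps in the solution, including small ones whose number and location are unknown.

To do this we let the velocities of the walls maximize a penalized first moment of $\rho$. Maximality has two consequences. A wall of width $\sqrt t$ contains mass $O(t^{-1/2})$, and a change of walls alters the almost monotone quantity in the favourable direction. A Strichartz estimate then shows that the error is integrable.

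The localized functional and its monotonicity for fixed walls are due to \cite{MMT2}. The modulation theory goes back to Weinstein \cite{W85,W86}. The use of a maximum of convex functions to avoid cutting through clusters has a precedent in Graf's vector field for the linear $N$-body problem \cite{Graf}. Theorem \ref{vel} is a nonlinear counterpart of the existence of the asymptotic velocity in that problem \cite{Der}. For \eqref{nls}, Tao \cite{Tao} showed that in high dimensions, for mass supercritical nonlinearities, bounded solutions split into radiation and finitely many compact pieces. That result does not give velocities to the pieces, and we are not aware of an earlier version of theorem \ref{vel}.

\subsubsection{Notation}
\begin{itemize}
\item $\langle w_1,w_2\rangle=\operatorname{Re}\int w_1\bar w_2$. The symbol $\|\cdot\|$ denotes the $H^1$ norm, and $\|\cdot\|_r$ the $L^r$ norm.
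\item $C,c$ are positive constants which may change from line to line. They never depend on the length of the time interval.
\item For $p\in\{p_1,p_2\}$ put $q_p=\frac{4(p+1)}{d(p-1)}$. Then $(q_p,p+1)$ is a Strichartz pair, and $q_p>2$ by (H2). Define
\[
\sigma_p=\min(q_p,p+1)>2,\qquad \gamma=\min\Bigl(\frac12,\frac{\sigma_{p_1}-2}4,\frac{\sigma_{p_2}-2}4\Bigr)>0 .
\]
\item For $y\in\R^K$, $\gap(y)$ is the largest entry minus the second largest. It satisfies $|\gap(y)-\gap(y')|\le2|y-y'|_\infty$.
\item $R,\eps,S_\varphi$: \S\ref{resmod}. $\Psi,y^a,\psi_a,\varphi^a_k,Z,m_a,F_a,J$: \S\ref{growth}.
\end{itemize}

\subsection{The Cauchy problem and the virial identity}\label{cauchy}

We use the following standard facts \cite{Kato}, \cite[Chapter 4]{Caz}. Under (H1)--(H2), data in $H^1$ give a unique maximal solution in $C_tH^1\cap C^1_tH^{-1}$. It depends continuously on the data, conserves mass and energy, and can be continued as long as $\|u(t)\|$ stays bounded. Also $u$ and $\nabla u$ belong to $L^{q_p}_{t,\rm loc}L_x^{p+1}$ for $p\in\{p_1,p_2\}$. This regularity justifies, by mollification in $x$, the local conservation laws
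\[
\partial_t\rho+\operatorname{div}j=0,\qquad
\partial_tj+\operatorname{div}\operatorname{Re}(\nabla\bar u\otimes\nabla u)=\tfrac14\nabla\Delta\rho+\nabla N(\rho).
\]
Let $\psi(t,x)$ be real and smooth, with derivatives of positive order bounded in $x$, locally uniformly in $t$. Write $\partial_0=\partial_t$ and $(z_0,\dots,z_d)=(u,-i\nabla u)$. The conservation laws give
\begin{equation}\label{virial}
\frac d{dt}\int\bigl(\partial_t\psi\,\rho+\nabla\psi\cdot j\bigr)
=\int\Bigl(\sum_{\alpha,\beta=0}^d\partial_\alpha\partial_\beta\psi\,\operatorname{Re}(\bar z_\alpha z_\beta)-\tfrac14\Delta^2\psi\,\rho-\Delta\psi\,N(\rho)\Bigr).
\end{equation}
The double sum is non-negative wherever $\psi$ is convex in $(t,x)$.

\subsection{Hypotheses on the solitons}\label{hyp}

Let $K\ge2$. Each profile is required to satisfy two conditions.
\begin{itemize}
\item[(SOL)] $Q_k\in H^2$ is positive and radial, and $Q_k+|\nabla Q_k|\le Ce^{-c|x|}$.
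\item[(POS)] For all $\eta\in H^1$,
\[
\int\bigl(\tfrac12|\nabla\eta|^2+\omega_k|\eta|^2\bigr)-\langle Df(Q_k)\eta,\eta\rangle\ge c\|\eta\|^2-C\Bigl(\langle\eta,Q_k\rangle^2+\langle\eta,iQ_k\rangle^2+\sum_{\alpha=1}^d\langle\eta,\partial_\alpha Q_k\rangle^2\Bigr).
\]
\end{itemize}
These are the usual conditions for the stability of one soliton. They hold for the ground state of $f(u)=|u|^{p-1}u$ for every $\omega_k>0$, $d\ge1$ and $1<p<1+\frac4d$. This is Weinstein's coercivity theorem \cite{W85,W86}, combined with non-degeneracy of the ground state \cite{Kwong,CGNT}.

The velocities are subject to
\begin{itemize}
\item[(VEL)] $|\omega_k-\omega_l|<\frac12|v_k-v_l|^2$ for all $k\ne l$.
\end{itemize}
For $d=1$ this is the condition on relative speeds of \cite{MMT2}, in our normalization. For equal frequencies it says only that the velocities are distinct.

Finally, the initial centres $x_k^0$ should be far apart and receding, in the following sense.
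\begin{itemize}
\item[(SEP)] There are $\zeta_1,\dots,\zeta_K\in\R$ with $(v_k-v_l)\cdot x_k^0+\zeta_k-\zeta_l\ge L$ for all $k\ne l$.
\end{itemize}
For $K=2$ this means $(v_1-v_2)\cdot(x_1^0-x_2^0)\ge2L$. For $d=1$ it holds with $L\ge cL'$ if the centres are ordered like the velocities, with gaps at least $L'$: choose $\zeta_k$ so that consecutive lines $v_kx+\zeta_k$ cross at the midpoints of the gaps. In any dimension it holds with $L\ge cT$ for $x_k^0=\xi_k+v_kT$, with $\xi_k$ fixed and $T$ large: take $\zeta_k=-\frac12|v_k|^2T$.

\subsection{The main theorems}\label{main}

\subsubsection{Stability of sums of solitons}

\begin{theorem}\label{stab}
Assume (H1), (H2), (SOL), (POS) and (VEL). There are positive constants $\delta_0,L_0,C,c$, depending only on $d$, $f$ and the $(Q_k,\omega_k,v_k)$, with the following property. Let the $x_k^0$ satisfy (SEP) with $L\ge L_0$, let $\theta_k^0\in\R$, and suppose that
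\[
\delta=\Bigl\|u(0)-\sum_kR_k(x_k^0,\theta_k^0)\Bigr\|_{H^1}\le\delta_0 .
\]
Then the solution of \eqref{nls} exists for all $t\ge0$. There are $C^1$ functions $x_k(t),\theta_k(t)$, with $|x_k(0)-x_k^0|+|\theta_k(0)-\theta_k^0|\le C\delta$, such that for all $t\ge0$
\[
\Bigl\|u(t)-\sum_kR_k(x_k(t),\theta_k(t))\Bigr\|_{H^1}+\sum_k\Bigl(|\dot x_k-v_k|+\bigl|\dot\theta_k-\omega_k-\tfrac12|v_k|^2\bigr|\Bigr)\le C(\delta+e^{-cL}).
\]
\end{theorem}
The proof is in \S\ref{pfstab}.

\subsubsection{Asymptotic velocities}

The next theorem assumes neither smallness, symmetry nor closeness to solitons.

\begin{theorem}\label{vel}
Assume (H1)--(H2), and let $u$ be a solution on $[0,\infty)$ with $\sup_t\|u(t)\|_{H^1}<\infty$.

(i) There is a measure $\mu_\infty$ on $\R^d$, of total mass $\|u(0)\|_2^2$, such that for every bounded continuous $\phi$
\[
\lim_{t\to\infty}\int\phi(x/t)\,|u(t,x)|^2dx=\int\phi\,d\mu_\infty .
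\]

(ii) Suppose that $X(t)$ is a continuous curve, that $r(t)=o(t)$, and that
\[
\liminf_{t\to\infty}\int_{|x-X(t)|\le r(t)}|u(t,x)|^2dx>0 .
\]
Then $X(t)/t$ converges to an atom of $\mu_\infty$. In particular, in theorem \ref{stab} each $x_k(t)/t$ has a limit.
\end{theorem}
The proof is in \S\ref{pfvel}.

\begin{corollary}
Let $f(u)=|u|^{p-1}u$ with $1<p<1+\frac4d$. Then theorem \ref{vel} applies to every $H^1$ solution, and theorem \ref{stab} applies to all $\omega_k>0$ and $v_k$ satisfying (VEL).

Let $U$ be a multi-soliton with such parameters, and let $\eta>0$. There are $T,\delta>0$ such that, if $\|u(0)-U(0)\|\le\delta$, then $\|u(t)-U(t)\|\le\eta$ for $0\le t\le T$, and $u(t)$ is within $\eta$ of a sum $\sum_kR_k(x_k(t),\theta_k(t))$ for all $t\ge T$.
\end{corollary}
\proof In this range all solutions are global and bounded in $H^1$, by the conservation laws and the Gagliardo--Nirenberg inequality. For the last assertion take $T$ large, use continuous dependence on $[0,T]$, and apply theorem \ref{stab} from time $T$.\myqed

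\begin{remark}{\rm
We have removed the flatness assumption of \cite{MMT2} and the restriction on the dimension, but not the condition on the speeds. (VEL) says that the $k$th ray $x=v_kt$ lies in the region where the $k$th of the functions $v_l\cdot x-(\omega_l+\frac12|v_l|^2)t$ is strictly the largest, and the proof depends on this. We make no claim about slowly separating solitons of different frequencies, nor about asymptotic stability.}
\end{remark}

\section{Stability: proof of theorem \ref{stab}}\label{pfstab}

We first state the results needed from modulation theory and the main growth estimate, and then deduce the theorem. The deferred proofs are in \S\ref{modth} and \S\ref{pfgrowth}.

\subsection{Results from modulation theory}\label{resmod}

Write $u=R+\eps$, where $R=\sum_kR_k$ and $R_k=R_k(x_k,\theta_k)$. Define
\[
T_{k,0}=iR_k,\qquad T_{k,\alpha}=e^{i\theta_k+iv_k\cdot(x-x_k)}(\partial_\alpha Q_k)(x-x_k)\quad(1\le\alpha\le d).
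\]
The parameters are fixed by the constraints
\begin{equation}\label{orth}
\langle\eps,T_{k,\alpha}\rangle=0,\qquad 1\le k\le K,\quad 0\le\alpha\le d .
\end{equation}

\begin{lemma}\label{mod}
There are $\eta_1,D_1>0$ with the following property. Suppose that $u$ is at distance $\eta\le\eta_1$ in $H^1$ from a sum of the $R_k$ whose centres are at least $D_1$ apart. Then \eqref{orth} is achieved by a locally unique change of the parameters, of size at most $C\eta$, and $\|\eps\|\le C\eta$.

Along a solution these parameters continue as $C^1$ functions of $t$, as long as $\|\eps\|\le\eta_1$ and the least distance $D$ between centres is at least $D_1$. They satisfy
\begin{equation}\label{modeq}
|\dot x_k-v_k|+\bigl|\dot\theta_k-\omega_k-\tfrac12|v_k|^2\bigr|\le C(\|\eps\|+e^{-cD}).
\end{equation}
\end{lemma}

Let $\varphi_1,\dots,\varphi_K\ge0$ be functions with sum one. The localized augmented Hamiltonian is
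\[
S_\varphi(u)=E(u)+\sum_k\int\varphi_k\bigl((\omega_k+\tfrac12|v_k|^2)\rho-v_k\cdot j\bigr).
\]
Put $M_k=\|Q_k\|_2^2$, $S_*=\sum_k(E(Q_k)+\omega_kM_k)$ and $n_k=\langle\eps,R_k\rangle$.

\begin{lemma}\label{coer}
Suppose that \eqref{orth} holds and that $\varphi_k=1$ on the ball $B(x_k,D)$ for each $k$. If $\|\eps\|$ is small enough and $D$ is large enough, then
\begin{gather}
c_0\|\eps\|^2-C_1|n|^2-Ce^{-cD}\le S_\varphi(u)-S_*\le C(\|\eps\|^2+e^{-cD}),\label{Sexp}\\
\int\varphi_k\rho-M_k=2n_k+O(\|\eps\|^2+e^{-cD}).\label{Mexp}
\end{gather}
The constants, including $c_0>0$, are independent of $\varphi$.
\end{lemma}

\subsection{The main growth estimate}\label{growth}

This subsection does not involve solitons. Fix an even probability density $\varpi\in C_c^\infty((-1,1)^K)$, and define the smoothed maximum
\[
\Psi(y,h)=\int\max_k(y_k+hY_k)\,\varpi(Y)\,dY,\qquad y\in\R^K,\ h>0 .
\]
Its properties are listed in lemma \ref{psi}.

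Let $B\ge1$, and let $u$ solve \eqref{nls} on a time interval starting at $t_0>0$, with $\|u(t)\|\le B$. Let $b_k\in\R^d$ and $\beta_k,M_k\in\R$ have modulus at most $B$, and let $\zeta'_k\in\R$ be arbitrary. For $a\in\R^K$ and a smooth positive width $h(t)$, define
\[
y^a_k(t,x)=b_k\cdot x+(a_k-\beta_k)t+\zeta_k',\qquad \psi_a=\Psi(y^a,h),\qquad\varphi_k^a=\frac{\partial\Psi}{\partial y_k}(y^a,h).
\]
The $\varphi^a_k$ form a partition of unity. With
\[
Z(t,r)=\{x:\gap(y^a(t,x))\le r\},
\]
they are locally constant outside $Z(t,2h(t))$. We call this set the {\em wall}.

The moment $\int\psi_a\rho$ may be infinite, so we renormalize it. Let $\psi_*(x)=\Psi((b_k\cdot x)_k,1)$. Then $\psi_a-\psi_*$ is bounded in $x$, and we set
\[
m_a(t)=\int(\psi_a-\psi_*)\rho\,dx+\int_{t_0}^t\!\int\nabla\psi_*\cdot j\,dx\,dt' .
\]
A prime on $m_a$, and on $F_a$ below, denotes the time derivative with $a$ fixed. By the continuity equation
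\begin{equation}\label{mprime}
m_a'=\int(\partial_t\psi_a\,\rho+\nabla\psi_a\cdot j)=\sum_k\int\varphi^a_k\bigl(b_k\cdot j+(a_k-\beta_k)\rho\bigr)+\dot h\int\partial_h\Psi(y^a,h)\,\rho .
\end{equation}

\begin{lemma}[Fixed walls]\label{fixed}
For each fixed $a$, with $Z=Z(t,2h(t))$ and $C=C(d,f,K,B)$,
\[
m_a''\ge-C(|\ddot h|+h^{-3})\int_Z\rho-\frac Ch\int_Z\bigl(|u|^{p_1+1}+|u|^{p_2+1}\bigr).
\]
\end{lemma}

Now take $h(t)=\sqrt t$, fix $\kappa\ge1$, and define
\[
F_a(t)=m_a(t)-t\Bigl(a\cdot M+\frac\kappa2|a|^2\Bigr).
\]
The penalty is linear in $t$, so $F_a''=m_a''$.

\begin{theorem}[Main growth estimate]\label{mono}
For each $t$ the function $a\mapsto F_a(t)$ attains its maximum. Let $a(t)$ be any maximizer, write $\varphi_k=\varphi_k^{a(t)}(t,\cdot)$, and put
\[
J(t)=\sum_k\int\varphi_k(b_k\cdot j-\beta_k\rho)+\frac1{2\kappa}\sum_k\Bigl(\int\varphi_k\rho-M_k\Bigr)^2 .
\]
There are $t_*$ and $C$, depending only on $d,f,K,B,\kappa$, such that for $t_0\ge t_*$:

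(i) $|a(t)|\le2KB^2/\kappa$;

(ii) $|F'_{a(t)}(t)-J(t)|\le Ct^{-1/2}$;

(iii) $J(t_2)\ge J(t_1)-Ct_1^{-\gamma}$ whenever $t_0\le t_1\le t_2$.
\end{theorem}
No regularity of $t\mapsto a(t)$ is asserted or used.

\subsection{Completion of the proof of theorem \ref{stab}}

\subsubsection{The walls avoid the solitons}

Translate time so that the initial time is $t_0=L$. Let $V=\max_k|v_k|>0$. By (VEL) there is $\sigma\in(0,1]$ with $\frac12|v_k-v_l|^2-|\omega_k-\omega_l|\ge\sigma$ for $k\ne l$. Put $D(t)=\sigma t/(16V)$. For $s\in\R^K$ take
\[
b_k=v_k,\qquad\beta_k=\omega_k+s_k+\tfrac12|v_k|^2,\qquad\zeta'_k=\zeta_k+\beta_kL .
\]
At the point $x=x_k^0+v_k(t-L)+e$ we have
\begin{align*}
y_k^a-y_l^a={}&\bigl[(v_k-v_l)\cdot x_k^0+\zeta_k-\zeta_l\bigr]+(t-L)\bigl[\tfrac12|v_k-v_l|^2-\omega_k+\omega_l\bigr]\\
&-(s_k-s_l)(t-L)+(a_k-a_l)t+(v_k-v_l)\cdot e .
\end{align*}
The first line is at least $L+\sigma(t-L)\ge\sigma t$. Therefore
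\begin{equation}\label{geom}
y_k^a-y_l^a\ge\tfrac12\sigma t\qquad\text{if }l\ne k,\quad|s|,|a|\le\sigma/16,\quad|e|\le2D(t).
\end{equation}

Fix $B$ so that it bounds $|b_k|$, $|\beta_k|$, $M_k$ and $\|R+\eps\|$ whenever $|s|\le1$ and $\|\eps\|\le1$. Then fix $\kappa\ge1$ with $2KB^2/\kappa\le\sigma/16$. Next a small $\eta_0>0$ will be chosen, and finally $\delta_0$ and $L_0$.

Consider an interval $[L,T]$ on which the decomposition of lemma \ref{mod} exists and
\begin{equation}\label{boot}
\|\eps(t)\|\le\eta_0,\qquad|x_k(t)-x_k^0-v_k(t-L)|\le D(t).
\end{equation}
By \eqref{geom} the balls $B(x_k(t),D(t))$ are disjoint. The same applies initially to the balls about the $x_k^0$, so such an interval exists. If $|s|,|a|\le\sigma/16$ and $2h<\frac12\sigma t$, then \eqref{geom} and lemma \ref{psi} show that
\begin{equation}\label{avoid}
\varphi^a_k=1\ \text{ on }B(x_k(t),D(t)),\qquad B(x_k(t),D(t))\cap Z(t,2h)=\emptyset .
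\end{equation}
For $\eta_0$ small and $L$ large, integration of \eqref{modeq} improves the second bound in \eqref{boot} to $\frac12D(t)$. It remains to improve the first.

\subsubsection{Growth of the energy norm}\label{gen}

Choose the auxiliary parameter $s$ in terms of the solution at the final time:
\[
s=A\,n(T),\qquad A=\tfrac12C_1+2 .
\]
Then $|s|\le C\|\eps(T)\|\le\sigma/16$ if $\eta_0$ is small. With this $s$ held fixed, apply theorem \ref{mono} on $[L,T]$. By part (i) and the choice of $\kappa$, \eqref{avoid} holds for $a=a(t)$ and $h=\sqrt t$, so lemma \ref{coer} is available.

Write $\Lambda_k(t)=\int\varphi_k\rho-M_k$. The definitions give
\[
E(u)-J(t)=S_\varphi(u(t))+s\cdot(M+\Lambda(t))-\frac{|\Lambda(t)|^2}{2\kappa}.
\]
Conservation of energy and part (iii) imply
\begin{equation}\label{key}
S_\varphi(u(T))+s\cdot\Lambda(T)-\frac{|\Lambda(T)|^2}{2\kappa}\le S_\varphi(u(L))+s\cdot\Lambda(L)+CL^{-\gamma},
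\end{equation}
where each side uses the partition belonging to its own time.

Subtract $S_*$ from both sides. By \eqref{Sexp}, \eqref{Mexp} and $\kappa\ge1$, the left side is at least
\[
c_0\|\eps(T)\|^2+(2A-C_1-4)|n(T)|^2-C\bigl(\|\eps(T)\|^3+e^{-cL}\bigr),
\]
and the middle term vanishes. Since $\|\eps(L)\|\le C\delta$, the right side is at most $C(\delta^2+\delta\|\eps(T)\|+L^{-\gamma})$. For $\eta_0$ small we conclude that
\begin{equation}\label{first}
\|\eps(T)\|\le C(\delta+L^{-\gamma/2}).
\end{equation}
For $\delta_0$ small and $L_0$ large this is less than $\eta_0/2$. By continuity, and because $\|u\|$ stays bounded, the solution is global and \eqref{boot} and \eqref{first} hold for all $T\ge L$.

This proves the theorem with $L^{-\gamma/2}$ in place of $e^{-cL}$.

\subsubsection{Improvement of the dependence on the separation}

We repeat the argument with fixed walls, taking $a=0$ and $h=\vartheta t$ for a constant $0<\vartheta\le\sigma/8$. As before $s=An(T)$, and \eqref{avoid} holds. Put $\nu(T)=\sup_{[L,T]}\|\eps\|$.

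Outside the balls $B(x_k(t),D(t))$, the $L^2$, $L^{p_1+1}$ and $L^{p_2+1}$ norms of $u$ are at most $C(\|\eps\|+e^{-ct})$. Since $\ddot h=0$, lemma \ref{fixed} gives on $[L,T]$
\[
m_0''\ge-C_\vartheta\bigl(t^{-3}\nu(T)^2+t^{-1}\nu(T)^{p_1+1}+e^{-ct}\bigr).
\]
The last term of \eqref{mprime} is supported in the wall, and is bounded by $C\vartheta(\|\eps(t)\|^2+e^{-ct})$. Using $E-m_0'$ in place of $E-J$ in \S\ref{gen}, we obtain
\begin{align*}
c_0\|\eps(T)\|^2\le{}&C\bigl(\delta^2+\delta\|\eps(T)\|+\|\eps(T)\|^3+\vartheta\|\eps(T)\|^2\bigr)\\
&+C_\vartheta\bigl(L^{-2}\nu(T)^2+\nu(T)^{p_1+1}\log T+e^{-cL}\bigr),
\end{align*}
with $C$ independent of $\vartheta$. Fix $\vartheta$ small, and put $\delta_1=\delta+e^{-cL/2}$. Taking the supremum over the final time gives, for $\delta_0$ small and $L_0$ large,
\[
\nu(T)^2\le C_2\bigl(\delta_1^2+\nu(T)^{p_1+1}\log T\bigr).
\]
We may enlarge $C_2$ so that $\nu(L)^2\le C_2\delta_1^2$.

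Let $T_1=\delta_1^{-2/\gamma}$. If $T_1\le L$, then \eqref{first} already gives $\|\eps\|\le C\delta_1$. Otherwise, since $\delta_1^{p_1-1}\log T_1\to0$ as $\delta_1\to0$, continuity shows that $\nu(T_1)^2\le2C_2\delta_1^2$.

By \eqref{geom} with $s=a=0$, the centres $x_k(T_1)$ satisfy (SEP) with $L$ replaced by $\sigma T_1/2$. We can therefore apply \eqref{first} to the solution started at time $T_1$. The modulation parameters are unchanged, by local uniqueness, and for $t\ge T_1$
\[
\|\eps(t)\|\le C\bigl(\delta_1+T_1^{-\gamma/2}\bigr)\le C\delta_1 .
\]
Together with \eqref{modeq} this proves theorem \ref{stab}.\myqed

\section{Modulation theory}\label{modth}

The arguments here are of a standard type \cite{W86,MMT2}. We give them because $f$ is only $C^1$, and because lemma \ref{coer} must be uniform in the partition.

We use two consequences of (SOL). First, products of profiles, or of their first derivatives, with centres a distance $D$ apart have integral $O(e^{-cD})$. Second, $f$ is Lipschitz on bounded sets, so $|f(R)-\sum_kf(R_k)|$ is bounded pointwise by a multiple of the sum of all but the largest of the $|R_k|$. The same holds for $G(|\cdot|^2)$. Hence
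\begin{equation}\label{inter}
\Bigl\|f(R)-\sum_kf(R_k)\Bigr\|_2+\Bigl\|G(|R|^2)-\sum_kG(|R_k|^2)\Bigr\|_1\le Ce^{-cD}.
\end{equation}

\subsection{Proof of lemma \ref{mod}}

The derivative of $R_k$ in $\theta_k$ is $T_{k,0}$. Its derivative in the $\alpha$th component of $x_k$ is $-T_{k,\alpha}-(v_k)_\alpha T_{k,0}$. For each $k$ the $T_{k,\alpha}$ are non-zero and mutually orthogonal, since $Q_k$ is real and radial.

The Jacobian of $(\langle u-R,T_{k,\alpha}\rangle)_{k,\alpha}$ with respect to the parameters is therefore a fixed invertible block diagonal matrix, plus $O(\|u-R\|_2+e^{-cD})$. The implicit function theorem gives the first assertion, with uniform constants. The parameters are $C^1$ in time because $u\in C^1_tH^{-1}$ and $Q_k\in H^2$.

The remainder satisfies
\[
\partial_t\eps=\tfrac i2\Delta\eps+i\Bigl(f(R+\eps)-\sum_kf(R_k)\Bigr)-\sum_k\Bigl(\bigl(\dot\theta_k-\omega_k-\tfrac12|v_k|^2\bigr)\partial_{\theta_k}R_k+(\dot x_k-v_k)\cdot\partial_{x_k}R_k\Bigr).
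\]
By (H2), the Sobolev inequality and \eqref{inter}, the first two terms are $O(\|\eps\|+e^{-cD})$ in $H^{-1}$. Differentiating \eqref{orth} in time and inverting the same Jacobian gives \eqref{modeq}.\myqed

\subsection{Proof of lemma \ref{coer}}

The balls $B(x_k,D)$ are disjoint, because the $\varphi_k$ are non-negative with sum one. Expanding $|R+\eps|^2$ gives \eqref{Mexp}. For \eqref{Sexp}, write
\[
S_\varphi(u)=\int\sum_k\varphi_ke_k(u)-\int G(|u|^2),\qquad e_k(w)=\tfrac12|\nabla w-iv_kw|^2+\omega_k|w|^2 .
\]
Each $e_k(w)$ is pointwise comparable to $|\nabla w|^2+|w|^2$.

Since $R$ is bounded and $Df$ is continuous, (H2) gives, for every $\eta>0$,
\[
|Df(R+\tau\eps)-Df(R)|\le\eta+C_\eta|\eps|^{p_2-1},\qquad0\le\tau\le1 .
\]
Taylor's formula and the Sobolev inequality then imply
\[
\int G(|R+\eps|^2)=\int G(|R|^2)+2\langle f(R),\eps\rangle+\langle Df(R)\eps,\eps\rangle+o(1)\|\eps\|^2 .
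\]
Here and below $o(1)\to0$ as $\|\eps\|\to0$ and $D\to\infty$. Since $Df(0)=0$, we also have $\|Df(R)-\sum_kDf(R_k)\|_\infty=o(1)$.

In the terms containing $R_k$, we can replace $\varphi_k$ by $1$ and the other $\varphi_l$ by $0$, at a cost $O(e^{-cD})$. The function $R_k$ is a critical point of $w\mapsto\int(e_k(w)-G(|w|^2))$, with critical value $E(Q_k)+\omega_kM_k$. Using \eqref{inter}, we obtain
\[
S_\varphi(u)-S_*=\int\sum_k\varphi_ke_k(\eps)-\sum_k\langle Df(R_k)\eps,\eps\rangle+o(1)\|\eps\|^2+O(e^{-cD}).
\]
This proves the upper bound.

For the lower bound let $\chi_k=\chi((x-x_k)/D)$, where $\chi$ is smooth, $0\le\chi\le1$, $\chi=1$ on $B(0,\frac12)$, and $\chi$ is supported in $B(0,1)$. Split the first integral using the weights $\chi_k^2$ and $1-\sum_k\chi_k^2$. Since $\nabla\chi_k=O(1/D)$, the first two terms on the right are together at least
\[
\sum_k\Bigl(\int e_k(\chi_k\eps)-\langle Df(R_k)\chi_k\eps,\chi_k\eps\rangle\Bigr)+c\int\Bigl(1-\sum_k\chi_k^2\Bigr)(|\nabla\eps|^2+|\eps|^2)-o(1)\|\eps\|^2 .
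\]
Apply (POS) to the $k$th bracket, after removing the phase and translation of $R_k$. By \eqref{orth}, $\langle\chi_k\eps,T_{k,\alpha}\rangle=o(1)\|\eps\|$. Also $\langle\chi_k\eps,R_k\rangle=n_k+o(1)\|\eps\|$. The bracket is thus at least
\[
c\int\chi_k^2(|\nabla\eps|^2+|\eps|^2)-Cn_k^2-o(1)\|\eps\|^2 .
\]
Summing over $k$ proves \eqref{Sexp}.\myqed

\section{Asymptotic velocities: proof of theorem \ref{vel}}\label{pfvel}

Let $\mu_t$ be the image of $\rho(t,x)\,dx$ under $x\mapsto x/t$. Take a smooth function with values in $[0,1]$ which is $0$ on $B(0,1)$ and $1$ outside $B(0,2)$. Rescale it by the factor $rt$, and integrate the continuity equation against it over $[0,t]$. This gives, for $t\ge1$,
\[
\mu_t(\{|y|\ge2r\})\le\int_{|x|\ge r}\rho(0,x)\,dx+\frac Cr .
\]
So $(\mu_t)_{t\ge1}$ is tight, and for (i) it suffices to show that there is only one limit point as $t\to\infty$.

Fix a unit vector $e$ and $\beta\in\R$. Apply theorem \ref{mono} with
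\[
K=2,\quad b_1=e,\quad b_2=0,\quad\beta_1=\beta,\quad\beta_2=0,\quad\zeta'=M=0,
\]
and any $\kappa\ge1$. The function $J$ is bounded, and part (iii) gives $\liminf J\ge\limsup J$. Hence $J(t)$ has a limit $J_\infty$.

Let $W(t)=\max_aF_a(t)$. It is locally Lipschitz, by part (i) and \eqref{mprime}. The function $W-F_{a(t)}$ is non-negative and vanishes at time $t$, so $W'(t)=F'_{a(t)}(t)$ wherever $W$ is differentiable. By part (ii), $W(t)/t\to J_\infty$.

Next, $|m_a-m_0|\le t|a|\,\|u\|_2^2$ by lemma \ref{psi}, and therefore
\[
0\le\frac{W(t)-m_0(t)}t\le\frac{\|u\|_2^4}{2\kappa}.
\]
The function $m_0$ is independent of $\kappa$, and a change of $t_0$ alters it only by a constant. Since $\kappa$ is arbitrary, $m_0(t)/t$ converges.

Subtract the functions $m_0$ belonging to two values $\beta<\beta'$. They have the same $\psi_*$, and $\Psi(\cdot,\sqrt t)$ differs from the maximum by at most $\sqrt t$. It follows that
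\[
\int\bigl[(e\cdot y-\beta)_+-(e\cdot y-\beta')_+\bigr]\,d\mu_t(y)
\]
converges as $t\to\infty$. The integrand is bounded and continuous. For a limit point $\mu$ of $\mu_t$, the limit equals $\int_\beta^{\beta'}\mu(\{e\cdot y>r\})\,dr$. Thus all limit points have the same one dimensional projections. They then have the same Fourier transform, and so coincide. This proves (i).

For (ii), let $m>0$ be the lower limit in the hypothesis. By tightness $X(t)/t$ is bounded for large $t$. If $X(t_n)/t_n\to y$ with $t_n\to\infty$, then every closed ball about $y$ has $\mu_\infty$-measure at least $m$. So $y$ is an atom of mass at least $m$, and there are only finitely many of these. The set of limit points of a bounded continuous curve is connected, so it consists of one point.

In theorem \ref{stab} the hypothesis holds for $X=x_k$ and a large constant $r$, because $\|\eps\|$ is small and the centres move apart.\myqed

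\section{Proof of the main growth estimate}\label{pfgrowth}

\subsection{Proof of lemma \ref{fixed}}

The function $\Psi$ is convex in $(y,h)$, and $y^a$ is affine in $(t,x)$. The space-time Hessian of $\psi_a$ is therefore a non-negative matrix plus the single term $\ddot h\,\partial_h\Psi$ in the $tt$ entry. By lemma \ref{psi},
\[
|\partial_h\Psi|\le1,\qquad|\Delta\psi_a|\le Ch^{-1},\qquad|\Delta^2\psi_a|\le Ch^{-3},
\]
and all three vanish outside $Z$. Insert this in \eqref{virial}, and use $|N(\rho)|\le C(|u|^{p_1+1}+|u|^{p_2+1})$.\myqed

\subsection{Proof of theorem \ref{mono}}

From now on $h=\sqrt t$.

\subsubsection{The first variation}

We have $\partial m_a/\partial a_k=t\int\varphi_k^a\rho$. So $m_a$ grows at most linearly in $a$, and $F_a(t)$ has a maximizer. At any maximizer
\begin{equation}\label{EL}
\kappa a_k=\int\varphi^a_k\rho-M_k ,
\end{equation}
which gives (i). By \eqref{mprime} and \eqref{EL},
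\[
F_a'(t)=\sum_k\int\varphi^a_k(b_k\cdot j-\beta_k\rho)+\kappa|a|^2-\frac\kappa2|a|^2+\frac1{2\sqrt t}\int\partial_h\Psi\,\rho=J(t)+O(t^{-1/2}).
\]
This is (ii).

\subsubsection{The wall is almost empty}

\begin{lemma}\label{empty}
If $a$ is a maximizer at time $t$, then
\[
\int_{Z(t,5\sqrt t)}\rho(t,x)\,dx\le\frac{100K\kappa}{\sqrt t}.
\]
\end{lemma}
\proof Let $\mathbf e_k$ be the $k$th coordinate vector of $\R^K$, and put $a^\pm=a\pm10t^{-1/2}\mathbf e_k$. Then $y^{a^\pm}=y^a\pm10h\,\mathbf e_k$. By maximality $F_{a^+}(t)+F_{a^-}(t)-2F_a(t)\le0$, which reads
\[
\int\bigl[\Psi(y^a+10h\mathbf e_k,h)+\Psi(y^a-10h\mathbf e_k,h)-2\Psi(y^a,h)\bigr]\rho\,dx\le100\kappa .
\]
The bracket is non-negative, by convexity.

Suppose that $x\in Z(t,5h)$, and that $y^a_k$ is a largest entry of $y^a$ at $x$. Then
\[
\max(y^a+10h\mathbf e_k)=y^a_k+10h,\qquad\max(y^a-10h\mathbf e_k)\ge y^a_k-5h .
\]
Since $|\Psi-\max|\le h$, the bracket is at least $5h-4h=h$ at such a point. Summing over $k$ proves the lemma.\myqed

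\subsubsection{The error on a unit time interval}

\begin{lemma}\label{step}
Let $a$ be a maximizer at time $\tau$, and let $I$ be the part of $[\tau-1,\tau+1]$ in the time interval under consideration. If $t_*$ is large, then
\[
\int_I\max(-F_a'',0)\,dt\le C\tau^{-1-\gamma}.
\]
\end{lemma}
\proof By (i), $|y^a(t,x)-y^a(\tau,x)|\le C$ for $t\in I$. Hence, for $t_*$ large,
\[
Z(t,2\sqrt t)\subset Z(\tau,3\sqrt\tau),\qquad t\in I .
\]
Let $\chi_0$ be the convolution of the indicator function of $\{\gap\le4\}\subset\R^K$ with a mollifier supported in $(-\frac12,\frac12)^K$. Put $\chi(x)=\chi_0(y^a(\tau,x)/\sqrt\tau)$. Then $\chi=1$ on $Z(\tau,3\sqrt\tau)$, $\chi=0$ outside $Z(\tau,5\sqrt\tau)$, and $|\nabla\chi|+|\Delta\chi|\le C\tau^{-1/2}$.

Lemma \ref{empty} gives $\|\chi u(\tau)\|_2\le C\tau^{-1/4}$. By the localized Strichartz estimate, lemma \ref{str}, for $p\in\{p_1,p_2\}$
\[
\int_I\int_{Z(t,2\sqrt t)}|u|^{p+1}dx\,dt\le C\tau^{-\sigma_p/4}\le C\tau^{-1/2-\gamma}.
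\]
Now apply lemma \ref{fixed}, recalling that $F_a''=m_a''$. On $I$ we have $h^{-1}\le C\tau^{-1/2}$ and $|\ddot h|+h^{-3}\le C\tau^{-3/2}$. Since $\gamma\le\frac12$, the claim follows.\myqed

\subsubsection{Changing the walls, and completion of the proof}

Let $\tau<\bar\tau\le\tau+1$, and put $a=a(\tau)$ and $\bar a=a(\bar\tau)$. By maximality, the $C^1$ function $F_{\bar a}-F_a$ is non-positive at $\tau$ and non-negative at $\bar\tau$. By the mean value theorem there is $t^\circ\in(\tau,\bar\tau)$ with
\[
F'_{\bar a}(t^\circ)\ge F'_a(t^\circ).
\]
Apply lemma \ref{step} to $\bar a$ on $[t^\circ,\bar\tau]$, and to $a$ on $[\tau,t^\circ]$. This gives
\[
F'_{\bar a}(\bar\tau)\ge F'_{\bar a}(t^\circ)-C\tau^{-1-\gamma}\ge F'_a(t^\circ)-C\tau^{-1-\gamma}\ge F'_a(\tau)-2C\tau^{-1-\gamma}.
\]
Divide $[t_1,t_2]$ into steps of length one, the last possibly shorter, and add these inequalities:
\[
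F'_{a(t_2)}(t_2)\ge F'_{a(t_1)}(t_1)-C\sum_{n\ge0}(t_1+n)^{-1-\gamma}\ge F'_{a(t_1)}(t_1)-Ct_1^{-\gamma}.
\]
Combined with (ii), this proves (iii).\myqed

\appendix
\section{Appendices}

\subsection{Properties of the smoothed maximum}

\begin{lemma}\label{psi}
The function $\Psi$ is smooth and convex on $\R^K\times(0,\infty)$, and has the following properties.

(a) $|\Psi(y,h)-\max_ky_k|\le h$ and $|\partial_h\Psi|\le1$.

(b) The derivatives $\partial\Psi/\partial y_k$ are non-negative, with sum one.

(c) All derivatives of order $n\ge1$ are $O(h^{1-n})$, uniformly in $y$.

(d) If $y_k-y_l>2h$ for every $l\ne k$, then $\Psi=y_k$ in a neighbourhood of $(y,h)$.
\end{lemma}
\proof $\Psi$ is an average of the convex functions $(y,h)\mapsto\max(y+hY)$, with $|Y|_\infty<1$. This gives convexity and (a). The gradient of $\max$ is almost everywhere a coordinate vector, which gives (b).

The first derivatives of $\Psi$ are
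\[
\int\nabla\!\max(y+w)\,h^{-K}\varpi(w/h)\,dw,\qquad\int\nabla\!\max(y+w)\cdot\frac wh\,h^{-K}\varpi(w/h)\,dw .
\]
These are convolutions of a bounded function with rescaled smooth kernels of compact support, so smoothness and (c) follow. In case (d) the maximum equals $y_k+hY_k$ on the support of $\varpi$, and $Y_k$ has mean zero.\myqed

\subsection{A localized Strichartz estimate}

\begin{lemma}\label{str}
Let $u$ solve \eqref{nls} on an interval $I$ of length at most $2$, with $\|u(t)\|\le B$, and let $\tau\in I$. Let $\chi(x)$ be smooth, with $0\le\chi\le1$ and bounded derivatives. Then for $p\in\{p_1,p_2\}$
\[
\int_I\int|\chi u|^{p+1}dx\,dt\le C(d,f,B)\bigl(\|\chi u(\tau)\|_2+\|\nabla\chi\|_\infty+\|\Delta\chi\|_\infty\bigr)^{\sigma_p}.
\]
\end{lemma}
\proof The function $w=\chi u$ solves
\[
i\partial_tw+\tfrac12\Delta w=-g(|u|^2)w+\mathcal E,\qquad\mathcal E=\nabla\chi\cdot\nabla u+\tfrac12(\Delta\chi)u .
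\]
Splitting according as $|u|\le1$ or $|u|>1$, we write $g(|u|^2)w$ as a sum of two terms, bounded by $C|u|^{p-1}|w|$ for $p=p_1$ and $p=p_2$ respectively. On a subinterval $I'$, the H\"older and Sobolev inequalities give
\[
\bigl\||u|^{p-1}w\bigr\|_{L^{q_p'}(I';L^{(p+1)/p})}\le C|I'|^{1-2/q_p}B^{p-1}\|w\|_{L^{q_p}(I';L^{p+1})}.
\]
The norm on the right is finite because $w\in L^\infty_tH^1$.

The non-endpoint Strichartz inequalities \cite[Theorem 2.3.3]{Caz} bound the $L^\infty_tL^2$ norm and both $L^{q_p}_tL^{p+1}$ norms of $w$ on $I'$. The bound is a constant times the sum of the $L^2$ norm of $w$ at any one time in $I'$, the two dual norms just estimated, and $\|\mathcal E\|_{L^1_tL^2}$. Since $q_p>2$, the dual norms can be absorbed when $|I'|$ is small in terms of $B$. Iterating a bounded number of times, starting from $\tau$, gives
\[
\|w\|_{L^{q_p}(I;L^{p+1})}\le C\bigl(\|w(\tau)\|_2+\|\nabla\chi\|_\infty+\|\Delta\chi\|_\infty\bigr).
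\]
Finally, $\|w(t)\|_{p+1}\le CB$ and $\sigma_p\le\min(q_p,p+1)$, so
\[
\int_I\|w\|_{p+1}^{p+1}dt\le C\int_I\|w\|_{p+1}^{\sigma_p}dt\le C\|w\|^{\sigma_p}_{L^{q_p}(I;L^{p+1})}.
\]
\myqed

\end{document}
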